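\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{clm}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\U}{\mathbb{U}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\osc}{\operatorname{osc}}

\title{Loop-erased random walk on planar graphs without an invariance principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yadin and Yehudayoff proved that loop-erased random walk on a planar graph converges to $\SLE_2$, provided that the random walk converges to Brownian motion. We show that for reversible walks this proviso holds automatically at almost all scales. We assume only that $\sum_e(c_e+c_e^{-1})d_e^2$ is bounded, where $c_e$ is the conductance of the edge $e$ and $d_e$ is the size of the faces next to it. Then, around most points and at all but a bounded number of scales, the walk is close to Brownian motion and its loop-erasure is close to $\SLE_2$, up to a linear map. The bound does not depend on the mesh. No symmetry or stationarity is assumed, and degrees and conductances may be unbounded.

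One example is the circle packing of an arbitrary triangulation of bounded degree. For such graphs we also show that Kenyon's exponent $3/4$ holds at most faces, however much the mesh varies from place to place.
\end{abstract}

\section{Introduction}

Let $G$ be a weighted graph. Erasing the cycles of a random walk on $G$, in the order in which they appear, leaves a simple path, called the \emph{loop-erased random walk} or LERW \cite{L80}. On $\Z^2$ this path is well understood. Kenyon \cite{K} proved that a LERW crossing a domain of size $n$ uses a given edge with probability $n^{-3/4+o(1)}$; see \cite{M,L14,BLV} for other lattices and sharper estimates. Lawler, Schramm and Werner \cite{LSW} proved that its scaling limit is $\SLE_2$. Yadin and Yehudayoff \cite{YY} showed that the lattice plays no role in the latter theorem: it suffices that the graph is planar and that the random walk converges to Brownian motion.

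This reduces the universality of $\SLE_2$ to an invariance principle. Invariance principles are known for percolation clusters \cite{BB}, for ergodic conductances \cite{Bis}, and for environments that are ergodic modulo scaling \cite{GMS}. In all these cases the graph is statistically homogeneous. In this paper we ask what is true for a single planar graph about which nothing of the kind is known.

Our main result, Theorem~\ref{thm:main}, says that \emph{every} planar network obeying one moment bound looks Brownian, and has an $\SLE_2$ loop-erasure, at all but boundedly many scales around a typical point. An inhomogeneous network can spoil any particular scale, but not many scales at many points.

One example is a triangulation with unit conductances, drawn by a circle packing with radii $r_v$. Here the moment bound follows from a bound on $\sum_v\deg(v)r_v^2$. If the degrees are bounded, this sum is at most a constant times the area covered, so the theorem applies whatever the combinatorics may be. Another example is $\delta\Z^2$ with arbitrary deterministic conductances such that the averages of $c_e$ and $1/c_e$ are bounded. A third is the super-critical percolation cluster, for which the bound holds with high probability because the diameters of the faces have exponential tails.

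A bounded number of scales cannot affect a critical exponent. Theorem~\ref{thm:exp} uses this to extend Kenyon's exponent to circle packings and similar embeddings.

The closest earlier work is that of Gwynne, Miller and Sheffield \cite{GMS}. Our moment bound is a deterministic version of their hypothesis, and, as they do, we compare harmonic coordinates in nested squares. The subadditive energy that we use is due to Dal Maso and Modica \cite{DM}; its additivity defect is the basis of quantitative homogenization \cite{AKM}. Counting exceptional scales is the method of quantitative differentiation \cite{DS}. The sources for the exponent are given in Section~\ref{sec:exp}.

\subsection{Definitions and notation}

Denote by $B(z,r)$ the open disc of radius $r$ around $z$, and let $\U=B(0,1)$. The area of a set $A$ is $|A|$.

\paragraph{Networks.}
A \emph{network} $G$ is a connected, locally finite graph drawn in $\C$ with straight edges that do not cross, such that all faces are bounded and every edge $e$ has a conductance $c_e>0$. (A finite graph covering $3\U$ may be extended arbitrarily.) The random walk on $G$ chooses an edge with probability proportional to its conductance. Let $d_e$ be the largest diameter of a face adjacent to $e$, and define
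\[
w_e=(c_e+c_e^{-1})\,d_e^2,\qquad \Lambda(G)=\sum_{e\,:\,e\cap3\U\neq\varnothing}w_e .
\]
For $z$ not on an edge, the \emph{local mesh} $\delta(z)$ is the diameter of the face containing $z$.

\paragraph{Regular scales.}
Curves are compared in the uniform metric modulo increasing reparametrization, and their laws in the corresponding Prohorov metric. A scale $r>0$ is \emph{$(\eps,K)$-regular at $z$} if there is a symmetric matrix $a$, with eigenvalues in $[K^{-1},K]$, such that the image of $G$ under $w\mapsto r^{-1}a^{-1/2}(w-z)$ has the following properties.
\begin{enumerate}
\item[(1)] Every face that meets $B(0,3/\eps)$ has diameter at most $\eps$.
\item[(2)] For every vertex $v\in B(0,1/\eps)$, the law of the walk from $v$, stopped on leaving $B(v,1/\eps)$, is within $\eps$ of that of Brownian motion stopped in the same way.
\item[(3)] For every such $v$, take the walk from $v$ stopped on leaving $B(v,1)$. The law of the loop-erasure of its reversal is within $\eps$ of radial $\SLE_2$ in $B(v,1)$, from a uniform boundary point to $v$.
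\end{enumerate}

\paragraph{Good networks.}
Following \cite{ABGN,Ch}, call a network \emph{$D$-good} if all inner angles of faces are at most $\pi-1/D$, the lengths of adjacent edges have ratio at most $D$, and all conductances lie in $[1/D,D]$. By the ring lemma, a circle packing in the plane of a bounded degree triangulation is $D$-good, with $D$ depending only on the degree bound \cite{ABGN}. Distant edges of a good network may have very different lengths.

\paragraph{Crossing the disc.}
Let $I$ and $I'$ be the arcs of $\partial\U$ of length $\pi/2$ centered at $-1$ and $1$. A \emph{boundary edge} joins a vertex in $\U$ to a vertex outside $\U$; we cut it where it meets $\partial\U$. Give a path that enters $\U$ through a boundary edge $b$ at $I$, and first leaves at $I'$, the weight $c_b$ times its random walk probability. Let $Z$ be the total weight. Denote by $\gamma$ the loop-erasure of a path chosen proportionally to its weight.

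\subsection{Main results}

\begin{theorem}\label{thm:main}
For all $\Lambda,\eta>0$ there exists $K$, and then for every $\eps>0$ there exists $N$, such that the following holds.

Let $G$ be a network with $\Lambda(G)\le\Lambda$. For all $z\in\U$ outside a set of area $\eta$, all but at most $N$ of the scales $r=2^{-k}\in[\delta(z),1]$ are $(\eps,K)$-regular at $z$.
\end{theorem}

\begin{theorem}\label{thm:exp}
For all $D,\eta,\eps>0$ there exists $\delta_0>0$ such that the following holds.

Let $G$ be a $D$-good network in which all faces meeting $3\U$ have diameter at most $\delta_0$. For all $z\in\U$ outside a set of area $\eta$, every edge $e$ of the face containing $z$ satisfies
\[
\delta(z)^{3/4+\eps}\le\PP[e\in\gamma]\le\delta(z)^{3/4-\eps}.
\]
\end{theorem}

These theorems fall short of a limit theorem at a prescribed point and scale, and no such theorem is true in this generality. For instance, give $\delta\Z^2$ conductance $1$ in the upper half plane and $2$ in the lower one. A walk from the real axis leaves a large disc below the axis with probability about $2/3$, which no linear image of Brownian motion does. So the exceptional set in Theorem~\ref{thm:main} is necessary. We also use reversibility, which \cite{YY} does not need, and we prove nothing about directed graphs.

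Here is an outline of the proof of Theorem~\ref{thm:main}. The effective conductivity of a dyadic square is at most the average conductivity of its four children. Along the squares containing a uniform point it is therefore a submartingale, which the moment bound makes bounded in $L^1$. So it is nearly constant over most long ranges of scales (Section~\ref{sec:pre}). On such a range, planarity turns energy estimates into uniform estimates (Section~\ref{sec:plan}). This yields an invariance principle from every starting vertex (Section~\ref{sec:conv}), and \cite{YY} applies.

For Theorem~\ref{thm:exp}, an exact formula expresses $\PP[e\in\gamma]$ through a loop mass and two harmonic functions on a double cover. Regular scales contribute as they do for Brownian motion. The difficulty is that these functions change sign, and might almost vanish after a single irregular scale. We exclude this by a quantitative form of the non-planarity of $K_{3,3}$.

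\section{Preliminaries}\label{sec:pre}

We use the main theorem of \cite{YY} in the following form.

\begin{theorem}[Yadin and Yehudayoff]\label{thm:YY}
Let $G_n$ be networks having $0$ as a vertex. Suppose that the walk on $G_n$, started at $0$ and stopped on leaving $\U$, converges in law to Brownian motion. Then the loop-erasure of its reversal converges in law to radial $\SLE_2$ from a uniform point of $\partial\U$.
\end{theorem}

In \cite{YY} the graphs $G_n$ are written as rescalings of one graph. The proof uses no relation between them, and the form above is the one applied in \cite{BLR}.

\subsection{Energy of a square}

Let $x_e$ be the midpoint of $e$. For $A\subset\C$ and a function $u$ on the vertices, define
\[
\mu(A)=\sum_{x_e\in A}w_e,\qquad \En(u;A)=\sum_{x_e\in A}c_e(\nabla_eu)^2,
\]
where $\nabla_eu$ is the increment of $u$ along $e$. Write $\En(u)=\En(u;\C)$. By the Cauchy--Schwarz inequality,
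\begin{equation}\label{eq:CS}
\sum_{x_e\in A}d_e|\nabla_eu|\le\mu(A)^{1/2}\,\En(u;A)^{1/2}.
\end{equation}

Let $Q$ be a half-open square. A vertex is \emph{free} for $Q$ if the midpoints of all its edges lie in $Q$. For $p\in\mathbb R^2$, let
\[
\nu(Q,p)=|Q|^{-1}\min\{\En(u;Q):u(v)=p\cdot v\text{ whenever $v$ is not free for $Q$}\}.
\]
The minimizer is harmonic at the free vertices and linear in $p$, so $\nu(Q,\cdot)$ is a quadratic form. The competitor $u(v)=p\cdot v$ gives
\begin{equation}\label{eq:nu}
0\le\nu(Q,p)\le|p|^2\mu(Q)/|Q|.
\end{equation}
Partition $Q$ into smaller squares $Q'$. An edge with midpoint in $Q'$ has no endpoint that is free for another square of the partition. Hence the minimizers in the squares $Q'$ glue to a competitor for $Q$, and
\begin{equation}\label{eq:sub}
|Q|\,\nu(Q,p)\le\sum_{Q'}|Q'|\,\nu(Q',p).
\end{equation}

\subsection{Flat squares}

Let $K\ge1$ and $m\in\mathbb N$. A square $Q$ of side $\ell$ is \emph{$(m,K)$-flat} if:
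\begin{enumerate}
\item[(F1)] $\mu(Q)\le K|Q|$.
\item[(F2)] For each of the $4^m$ dyadic subsquares $Q'$ of side $2^{-m}\ell$, and each $p\in\{(1,0),(0,1),(1,1)\}$,
\[
\Bigl|\frac{\mu(Q')}{|Q'|}-\frac{\mu(Q)}{|Q|}\Bigr|\le\frac1m,\qquad|\nu(Q',p)-\nu(Q,p)|\le\frac1m .
\]
\item[(F3)] Every face within distance $\ell$ of $Q$ has diameter at most $4^{-m}\ell$.
\end{enumerate}
Flatness is preserved when $G$ and $Q$ are translated or dilated together.

Fix a translate of the dyadic grid. Let $\mathcal D$ consist of its squares of side $1/4$ that meet $\U$, together with all their descendants. These squares lie in $2\U$.

\begin{lem}\label{lem:count}
Let $\Lambda(G)\le\Lambda$. Consider the squares $Q\in\mathcal D$ that satisfy \textup{(F1)}, contain a point $z$ with $\delta(z)$ at most the side of $Q$, and are not $(m,K)$-flat. Their areas sum to at most $C(m,K)\Lambda$.
\end{lem}

\begin{proof}
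We first treat (F2). Let $Y_Q$ be $\mu(Q)/|Q|$ or one of the three numbers $\nu(Q,p)$. By \eqref{eq:sub}, $Y_Q$ is at most the average of $Y_{Q'}$ over the descendants $Q'$ that lie $m$ generations below $Q$. By \eqref{eq:nu}, the sum of $|Q|Y_Q$ over one generation is at most $2\Lambda$, and (F1) implies $Y_Q\le2K$.

The function $\phi(y)=y-\log(1+y)$ is increasing and strictly convex, and $0\le\phi(y)\le y$. Hence
\begin{multline*}
\sum_{Q'}|Q'|\phi(Y_{Q'})-|Q|\phi(Y_Q)\\
\ge\sum_{Q'}|Q'|\bigl(\phi(Y_{Q'})-\phi(Y_Q)-\phi'(Y_Q)(Y_{Q'}-Y_Q)\bigr).
\end{multline*}
Every term on the right is nonnegative. If $Y_Q\le2K$ and $|Y_{Q'}-Y_Q|>1/m$ for some $Q'$, the right side is at least $c(m,K)|Q|$. The sum of the left side over $Q\in\mathcal D$ telescopes, and is at most $2m\Lambda$.

Now suppose that (F3) fails for a square $Q$ of side $\ell$ as in the statement. The closed $\ell$-neighborhood of $Q$ meets a face of diameter greater than $4^{-m}\ell$. It also meets an edge, because $\delta(z)\le\ell$. So it meets an edge $e$ of that face, and $\ell<4^md_e$. For fixed $e$ and $\ell$, the squares within distance $\ell$ of $e$ have total area at most $C\ell(d_e+\ell)$. Summing over dyadic $\ell<4^md_e$ gives $C(m)d_e^2\le C(m)w_e$. Finally, sum over the edges $e$, all of which meet $3\U$.
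\end{proof}

\section{Planarity and harmonic functions}\label{sec:plan}

In this section $G_n$ is a sequence of networks for which $Q=[0,1)^2$ is $(m_n,K)$-flat, where $m_n\to\infty$. Constants $C$ are universal. By (F1) and (F2), every disc of radius $s\ge2^{-m_n}$ contained in $Q$ has $\mu$-measure at most $CKs^2$.

For a segment or circle $\lambda$ that contains no vertex, let $\Gamma_\lambda$ be the union of the boundaries of the faces meeting $\lambda$. This is a connected subgraph, and the walk cannot cross $\lambda$ without visiting it. In a family of parallel segments or concentric circles, a given edge $e$ belongs to $\Gamma_\lambda$ for a set of parameters of length at most $2d_e$.

\subsection{Continuity}

\begin{lem}\label{lem:osc}
Let $B(x,4s)\subset Q$, with $s$ fixed and $n$ large. If $u$ is harmonic in $B(x,3s)$, then
\begin{equation}\label{eq:osc}
\bigl(\osc_{B(x,s/2)}u\bigr)^2\le CK\,\En\bigl(u;B(x,3s)\setminus B(x,s/2)\bigr).
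\end{equation}
Moreover, uniformly bounded functions $u_n$, harmonic on $G_n$ in a fixed open subset of $Q$, are asymptotically equicontinuous on its compact subsets.
\end{lem}

\begin{proof}
Let $\lambda$ be the circle of radius $t\in[s,2s]$ around $x$. By the maximum principle, the oscillation in \eqref{eq:osc} is at most $\sum_{e\in\Gamma_\lambda}|\nabla_eu|$. Integrate over $t$ and apply \eqref{eq:CS}. This proves \eqref{eq:osc}.

Suppose that $|u|\le1$ and that $u$ is harmonic in $B(x,3s_0)\subset Q$. Let $\chi$ be a cutoff that equals $1$ on $B(x,s_0)$, vanishes off $B(x,2s_0)$, and is $1/s_0$-Lipschitz. Testing the equation against $\chi^2u$ gives the Caccioppoli inequality
\[
\En(u;B(x,s_0/2))\le C\,\En(\chi)\le CK.
\]
Among $J$ disjoint annuli of the shape in \eqref{eq:osc} inside $B(x,s_0/2)$, one carries energy at most $CK/J$. So the oscillation of $u$ in the innermost disc is at most $CKJ^{-1/2}$.
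\end{proof}

\subsection{Small energy implies uniform closeness}

\begin{lem}\label{lem:unif}
Let $W_n$ be a set of vertices free for $Q$. Let $f_n$ be functions on the vertices that converge uniformly near $\overline Q$ to a continuous function $f$. Let $u_n$ be harmonic on $W_n$ and equal to $f_n$ elsewhere. If $\En(u_n-f_n)\to0$, then $\max|u_n-f_n|\to0$.
\end{lem}

\begin{proof}
Put $g=u_n-f_n$. Every edge with $\nabla_eg\ne0$ has its midpoint in $Q$. Let $\lambda$ be a horizontal or vertical chord of $[-1/2,3/2]^2$. The graph $\Gamma_\lambda$ contains a vertex outside $W_n$, so
\[
\max_{\Gamma_\lambda}|g|\le\sum_{e\in\Gamma_\lambda}|\nabla_eg|.
\]
By \eqref{eq:CS}, the integral of the right side over the position of $\lambda$ tends to $0$.

Fix a small $s>0$. For large $n$ we can thus choose a grid of chords, with spacing at most $s$, such that $|g|\le s$ on all the corresponding graphs $\Gamma_\lambda$. A walk started in $W_n$ visits one of these graphs, or leaves $W_n$, before moving distance $2s$. By optional stopping, $|u_n-f|$ is at most $s+o(1)$ plus the oscillation of $f$ over distance $2s$. Now let $s\to0$.
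\end{proof}

\section{Convergence of the walk and of its loop-erasure}\label{sec:conv}

\subsection{An invariance principle in flat squares}

\begin{prop}\label{prop:IP}
Let $G_n$ be as in Section~\ref{sec:plan}. There are a subsequence and a symmetric matrix $a$, with eigenvalues in $[(CK)^{-1},CK]$, such that the following holds.

Let $v_n\to v$ be vertices, and suppose that the closure of the ellipse $v+ta^{1/2}\U$ lies in the interior of $Q$. Then the walk from $v_n$, stopped on leaving $v_n+ta^{1/2}\U$, converges in law to Brownian motion with covariance $a$, started at $v$ and stopped on leaving $v+ta^{1/2}\U$.
\end{prop}

\begin{proof}
By \eqref{eq:nu}, we may assume that $\nu(Q,p)\to p\cdot ap$ for all $p$, where $0\le a\le K$. By (F2) and polarization, the same limit holds uniformly over the subsquares $Q'$ of side $2^{-m_n}$.

Let $X_n$ be the $\mathbb R^2$-valued function such that $p\cdot X_n$ is the minimizer for $\nu(Q,p)$.

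\begin{clm}
The maps $X_n$ converge uniformly to the identity, and the matrix-valued measures $\sum_{x_e\in Q}c_e(\nabla_eX_n)^{\otimes2}\delta_{x_e}$ converge weakly to $a\,dz$ on $Q$.
\end{clm}

\begin{proof}
Let $Y_n$ be obtained by gluing the minimizers of the subsquares $Q'$. Both assertions hold for $Y_n$: the first by the maximum principle in each $Q'$, the second by the convergence of $\nu(Q',\cdot)$. The function $X_n-Y_n$ is supported on the vertices free for $Q$, where $X_n$ is harmonic. Therefore
\[
\En(p\cdot X_n-p\cdot Y_n)=\sum_{Q'}|Q'|\,\nu(Q',p)-\nu(Q,p)\longrightarrow0 .
\]
The second assertion now follows from the Cauchy--Schwarz inequality, and the first from Lemma~\ref{lem:unif}.
\end{proof}

Apply \eqref{eq:osc} to $p\cdot X_n$ and let $n\to\infty$. This gives $|p|^2\le CK\,p\cdot ap$, the lower bound on $a$.

Next we identify exit distributions. Let $\Omega_n=v_n+sa^{1/2}\U$ converge to an ellipse $\Omega$ whose closure lies in the interior of $Q$. Let $\varphi$ be a polynomial with $\sum_{i,j}a_{ij}\partial_i\partial_j\varphi=0$. Put $f_n=\varphi\circ X_n$, and let $u_n$ be harmonic in $\Omega_n$ and equal to $f_n$ elsewhere.

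Since $X_n$ is harmonic and its increments tend to $0$ uniformly, Taylor's formula gives, for $x\in\Omega_n$,
\[
\sum_{y\sim x}c_{xy}\bigl(f_n(y)-f_n(x)\bigr)=\tfrac12\operatorname{tr}\bigl(D^2\varphi(x)A_n(x)\bigr)+o(1)\operatorname{tr}A_n(x),
\]
where $A_n(x)=\sum_{y\sim x}c_{xy}(X_n(y)-X_n(x))^{\otimes2}$. With $g_n=u_n-f_n$, summation by parts yields
\[
\En(g_n)=\tfrac12\sum_{x\in\Omega_n}g_n(x)\operatorname{tr}\bigl(D^2\varphi(x)A_n(x)\bigr)+o(1).
\]
The functions $g_n$ are bounded. By Lemma~\ref{lem:osc}, every subsequence has a further subsequence along which they converge locally uniformly in $\Omega$, to some $g$. By the claim, $\sum_xA_n(x)\delta_x$ converges weakly to $2a\,dz$ near $\overline\Omega$, and this limit gives no mass to $\partial\Omega$. So
\[
\En(g_n)\longrightarrow\int_\Omega g\,\operatorname{tr}(aD^2\varphi)\,dz=0.
\]
Lemma~\ref{lem:unif} now gives $u_n(v_n)\to\varphi(v)$. The polynomials $\varphi$ are dense in $C(\partial\Omega)$. Hence the exit distribution of $\Omega_n$ from $v_n$ converges to that of Brownian motion with covariance $a$.

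This holds for every convergent sequence $v_n$, so it holds uniformly over starting vertices in compact sets. Record the positions of the walk at its successive exits from translates of $sa^{1/2}\U$, each centered at the previous position. By the Markov property, these positions converge in law to their Brownian counterparts. Both the walk and Brownian motion stay within $C(K)s$ of the polygon through the recorded positions. Brownian motion enters the exterior of an ellipse immediately after reaching its boundary. Letting $s\to0$ proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $K_0=\max\{1,6\Lambda/\eta\}$, and let $K=CK_0$ with $C$ from Proposition~\ref{prop:IP}. We may assume $\eps<1$. Choose $j$ with $2^j\ge60\sqrt K/\eps$.

\begin{clm}\label{clm:reg}
There exists $m=m(\eps,K_0)$ such that the following holds. If a square $Q$ of side $\ell=2^jr$ is $(m,K_0)$-flat, and $z\in Q$ is at distance at least $\ell/6$ from $\partial Q$, then $r$ is $(\eps,K)$-regular at $z$.
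\end{clm}

\begin{proof}
Otherwise there are counterexamples with $m\to\infty$. Rescale them so that $Q=[0,1)^2$, and pass to the subsequence given by Proposition~\ref{prop:IP}. We test regularity with the limiting matrix $a$. Property (1) holds eventually by (F3). Suppose that (2) or (3) fails infinitely often, at vertices $v_n$. We may assume that $v_n$ converges. By the choice of $j$, Proposition~\ref{prop:IP} applies to the ellipses involved. It contradicts the failure of (2). Together with Theorem~\ref{thm:YY}, applied to affine images of the networks that send $v_n$ to $0$, it contradicts the failure of (3).
\end{proof}

We use the three dyadic grids translated by $(i/3,i/3)$, for $i=0,1,2$. In each generation, the lines of these grids are offset by thirds of the side length $\ell$. So each coordinate of a point $z$ is at distance less than $\ell/6$ from the lines of at most one grid. Hence, in at least one grid, $z$ is at distance at least $\ell/6$ from the boundary of its square.

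Let $E$ be the union of the squares, in the three families $\mathcal D$, with $\mu(Q)>K_0|Q|$. Summing over the maximal such squares gives $|E|\le3\Lambda/K_0\le\eta/2$.

Let $N(z)$ be the number of dyadic scales in $[\delta(z),1]$ that are not $(\eps,K)$-regular at $z$. Let $z\in\U\setminus E$. By Claim~\ref{clm:reg}, for each such scale $r\le2^{-j-2}$, the point $z$ lies in a square of side $2^jr$ that is counted in Lemma~\ref{lem:count}. Therefore
\[
\int_{\U\setminus E}N(z)\,dz\le\pi(j+2)+3C(m,K_0)\Lambda .
\]
Markov's inequality completes the proof. \qed

\section{The exponent $3/4$}\label{sec:exp}

Throughout this section $G$ is as in Theorem~\ref{thm:exp}, and $z$ is a point inside a face, at distance at least $\eta/20$ from $\partial\U$. Constants may depend on $D$ and $\eta$. Let $X$ be the union of the edges of $G$. Functions are extended linearly along edges; harmonic functions then become martingales for Brownian motion on $X$, the \emph{cable process}.

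We use the following standard properties of good networks; see \cite{ABGN} and \cite[Section~2]{Ch}.
\begin{enumerate}
\item[(P1)] Faces are convex. The sides of a face are comparable to its diameter, and its area to the square of its diameter. If $r\ge\delta(z)$, every face meeting $B(z,r)$ has diameter at most $Cr$.
\item[(P2)] (Harnack inequality.) A nonnegative function harmonic in $B(w,Cs)$ varies by a factor of at most $C$ on $X\cap B(w,s)$. Consequently it varies by a factor of at most $1+C\theta^c$ on $X\cap B(w,\theta s)$, for $0<\theta<1$.
\item[(P3)] (Weak Beurling estimate.) Let $w\in X$, and let a connected subset of $X$ join $B(w,\theta s)$ to the complement of $B(w,s)$. The cable process from $w$ hits this set before leaving $B(w,s)$ with probability at least $1-C\theta^c$. (Below the local mesh, $X$ is a star and this is elementary.)
\item[(P4)] With probability at least $c$, the walk from a vertex $v$ leaves $B(v,s)$ at a point with real part at least $\operatorname{Re}v+cs$ \cite[Theorem~1.4]{ABGN}.
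\item[(P5)] $c\le Z\le C$. Indeed, by \cite[Sections~6 and~7]{Ch}, this holds whenever the extremal length between the two arcs is bounded above and below.
\end{enumerate}

\subsection{An exact formula}

Let $\widetilde\U$ be the double cover of $\overline\U$ branched at $z$. It is again a closed disc. A \emph{spinor} is a function on the lifted graph that takes opposite values on the two sheets. Its absolute value is a function on $X\cap\overline\U$.

Choose a curve from $z$ to the boundary point $i$ that avoids the vertices, and use it to label the sheets. Let $U_I$ be the harmonic spinor with boundary values $1$ on $I$ in the first sheet, and $0$ off the lifts of $I$. Define $U_{I'}$ in the same way.

The \emph{loop measure} gives each rooted loop of length $n$ its random walk probability divided by $n$; we regard it as a measure on unrooted loops \cite[Chapter~9]{LL}. A loop is \emph{odd} if its winding number around $z$ is odd. Let $M$ be the mass of the odd loops in $\U$.

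The next identity is the version for weighted graphs of the formula in \cite{L14,BLV}, whose idea goes back to \cite{K,KW}.

\begin{lem}\label{lem:formula}
If $e=xy$ is an edge of the face containing $z$, then
\[
\PP[e\in\gamma]=\frac{c_e}{Z}\,e^{2M}\,\bigl|U_I(x)U_{I'}(y)-U_I(y)U_{I'}(x)\bigr| .
\]
\end{lem}

\begin{proof}
Let $V$ be the set of vertices in $\U$, and let $\Delta$ be the weighted Laplacian on $V$ with Dirichlet boundary conditions. Obtain $\Delta^-$ by changing the sign of the off-diagonal entry of an edge each time the edge crosses the cut. Expanding $\log\det$ in loops gives $\det\Delta^-/\det\Delta=e^{2M}$.

For a simple path $\pi$ from $I$ to $I'$, let $c(\pi)$ be the product of its conductances. By the standard formula for the law of LERW \cite[Chapter~9]{LL},
\[
Z\,\PP[\gamma=\pi]=c(\pi)\det\Delta_{V\setminus\pi}/\det\Delta .
\]
On the other hand, express the $2\times2$ minors of $(\Delta^-)^{-1}$ through complementary minors of $\Delta^-$, and expand these into two disjoint paths and cycles. Joining the two paths by $e$, we obtain
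\[
c_e\bigl(U_I(x)U_{I'}(y)-U_I(y)U_{I'}(x)\bigr)\det\Delta^-=\sum_{\pi\ni e}\sigma(\pi)\,c(\pi)\det\Delta^-_{V\setminus\pi}.
\]
Up to a fixed sign, $\sigma(\pi)$ is the product of two signs: the direction in which $\pi$ traverses $e$, and the parity of the number of crossings of the cut by $\pi$.

The path $\pi$ divides $\U$ in two, and $i$ lies on its left. So the parity records on which side of $\pi$ the point $z$ lies. This side is in turn determined by the direction in which $e$ is traversed, and changes with it. Hence $\sigma$ is constant. Finally, $\pi$ joins the face of $z$ to $\partial\U$, so no loop in $V\setminus\pi$ is odd. Thus $\det\Delta^-_{V\setminus\pi}=\det\Delta_{V\setminus\pi}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exp}}

Let $U=\alpha U_I+\beta U_{I'}$ with $\alpha^2+\beta^2=1$. For $r\ge\delta(z)$, let $m(r)$ be the maximum of $|U|$ on $X\cap\overline{B(z,r)}$. Let $L(r)$ be the mass of the odd loops contained in $B(z,r)$ but not in $B(z,r/2)$. We use the following two propositions.

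\begin{prop}\label{prop:spin}
There are constants $r_0,C>0$ such that, for small $\delta_0$ and for all $\alpha,\beta$:
\begin{enumerate}
\item[\textup{(1)}] $C^{-1}\le m(r_0)\le1$.
\item[\textup{(2)}] $m(2r)\le Cm(r)$ for $\delta(z)\le r\le r_0$. Also, $m(\delta(z))\le C\max\{|U(x)|,|U(y)|\}$ for every edge $xy$ of the face containing $z$.
\item[\textup{(3)}] For all $\theta,K$ there exists $\eps'>0$ such that $|m(2r)/m(r)-\sqrt2|\le\theta$ whenever $r\le\eps'$ is $(\eps',K)$-regular at $z$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:loop}
We have $L(r)\le C$ for all $r\le2$. For all $\theta,K$ there exists $\eps'>0$ such that $|L(r)-\frac18\log2|\le\theta$ whenever $r$ is $(\eps',K)$-regular at $z$.
\end{prop}

We first deduce the theorem. By (P1), $\Lambda(G)\le C$. Take $K$ from Theorem~\ref{thm:main} with $\eta/2$ in place of $\eta$. Fix a small $\theta$, take $\eps'$ from the two propositions, and then take $N$ from Theorem~\ref{thm:main}. Outside a set of area $\eta$, the point $z$ is at distance at least $\eta/20$ from $\partial\U$, and has at most $N$ scales that are not $(\eps',K)$-regular.

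An odd loop surrounds the face of $z$, so its diameter is at least $\delta(z)$. Summing Proposition~\ref{prop:loop} over dyadic scales gives
\[
M=\bigl(\tfrac18+O(\theta)\bigr)\log\frac1{\delta(z)}+O_\theta(1).
\]
Multiplying the estimates of Proposition~\ref{prop:spin} over the same scales gives
\[
\max\{|U(x)|,|U(y)|\}=\delta(z)^{1/2+O(\theta)}e^{O_\theta(1)},
\]
uniformly in $\alpha,\beta$. So both singular values of the matrix $(\alpha,\beta)\mapsto(U(x),U(y))$ are of this size. By Lemma~\ref{lem:formula} and (P5),
\[
\PP[e\in\gamma]=\delta(z)^{-1/4+1+O(\theta)}e^{O_\theta(1)}.
\]
Choose $\theta$ small and then $\delta_0$ small. \qed

\subsection{Proof of Proposition~\ref{prop:spin}}

Let $t>0$. By the maximum principle, every component of $\{U\ge t\}$ in the lifted graph reaches a boundary arc on which $U\ge t$. At most one lift of $I$ and one lift of $I'$ are such arcs. If there are two, they are consecutive among the four lifted arcs. Adding to $\{U\ge t\}$ these arcs and the gap between them, we obtain a connected set $P_t\subset\widetilde\U$. It is disjoint from its image $N_t$ under the exchange of sheets.

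A \emph{$t$-fork} is a connected finite union of arcs in $\widetilde\U$ that avoids $z$, $P_t$ and $N_t$, except that it has an endpoint in each of the three. Since $K_{3,3}$ is not planar,
\begin{equation}\label{eq:fork}
\text{there are no three $t$-forks that are disjoint apart from their endpoints.}
\end{equation}
Tutte \cite{T} used the same obstruction to show that harmonic embeddings do not degenerate. The next claim makes his argument quantitative.

\begin{clm}\label{clm:arms}
Let $s,t_0,T>0$ and $R\ge1$. For $i=1,2$, let $\lambda_i$ be a segment from $z$ to a point of $X$, such that $|U|\le t_0$ on $\lambda_i\cap X$. Let $\beta_i$ be a path in $X$ from the end of $\lambda_i$ to the set $\{|U|\ge T\}$, whose $s$-neighborhood lies in $\U\setminus\{z\}$. Let $A_i$ be the union of this neighborhood with $\lambda_i\setminus\{z\}$.

Suppose that $A_1$ and $A_2$ are disjoint subsets of $B(z,Rs)$, and that $A_1$ lies in an open half plane bounded by a line through $z$. Then $T\le C(R)\,t_0$.
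\end{clm}

\begin{proof}
Choose $\theta$ so that the probability in (P3) is at least $0.9$. Put $t_j=4^jt_0$, and suppose that $T\ge t_J$. For $1\le j\le J$, let $w_i^j$ be the first point of $\beta_i$ at which $|U|=t_j$. If $J$ is large in terms of $R$, the pigeonhole principle gives $j<j'$ with
\[
|w_i^j-w_i^{j'}|<\theta s\qquad\text{for both }i=1,2 .
\]
Let $t=t_{j'}$ and $w=w_i^j$. Fix a branch of $U$ in $B(w,s)$. Run the cable process from $w$ until $|U|=t$ or until it leaves $B(w,s)$.

The component of $\{|U|\ge t\}$ containing $w_i^{j'}$ reaches $\partial\U$. So, by (P3), the process stops with $|U|=t$ with probability at least $0.9$. If only one of the values $\pm t$ could be reached, optional stopping would give $|U(w)|\ge0.8\,t$. But $|U(w)|\le t/4$. Hence $w$ is joined within $B(w,s)\cap\{|U|<t\}$ both to $\{U=t\}$ and to $\{U=-t\}$.

Together with $\lambda_i$ and the part of $\beta_i$ up to $w$, these two connections lift to a $t$-fork above $A_i$. The set $A_1$ has two disjoint lifts, and each contains such a fork. With one fork above $A_2$, this contradicts \eqref{eq:fork}.
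\end{proof}

\paragraph{Proof of (2).}
Let $C_1$ be a large constant. It suffices to prove $m(2r)\le Ct_0$ in two cases:
\begin{itemize}
\item[(a)] $C_1\delta(z)\le r\le r_0$ and $t_0=m(r)$;
\item[(b)] $r=C_1\delta(z)$ and $t_0=\max\{|U(x)|,|U(y)|\}$.
\end{itemize}
If $t_0=0$, we apply the argument with arbitrarily small positive $t_0$. Let $T=m(2r)$, which we may assume positive. There is a path $\Gamma\subset\{|U|\ge T\}$ from $\overline{B(z,2r)}$ to $\partial\U$. Choose $w\in\Gamma$ with $|w-z|=4r$.

In case (b), move the branch point inside its face, to within $|x-y|/10$ of the midpoint of $xy$. This does not change $U$. We keep the name $z$ for the new point.

We now find a unit vector $\xi$ and points $x,y\in X\cap B(z,r)$ such that
\[
(w-z)\cdot\xi\ge cr,\qquad(x-z)\cdot\xi\ge cr,\qquad(y-z)\cdot\xi\le-cr,
\]
and such that $|U|\le t_0$ at the points of $X$ on $[z,x]\cup[z,y]$.

In case (a), let $\xi$ point from $z$ to $w$. Take for $x$ and $y$ the extreme vertices, in the directions $\pm\xi$, of faces containing $z\pm r\xi/C_1$. They lie in $B(z,r)$ by (P1).

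In case (b), keep the endpoints $x,y$ of the edge. Consider the two directions at angles $\pm\pi/8$ to it. One of them is at an angle at least $\pi/8$ from the perpendicular to $w-z$. Take it for $\xi$, changing its sign and exchanging $x$ with $y$ if necessary. By convexity, the two segments meet $X$ only at $x$ and $y$.

To construct $\beta_1$, follow the segment $[x,w]$, and replace each chord of a face by an arc of the boundary of that face. By convexity, the arc can be chosen in the half plane $\{\zeta:(\zeta-z)\cdot\xi\ge cr\}$. By (P1), $\beta_1\subset B(z,C_2r)$ for a constant $C_2$.

By (P1) again, there is a constant $C_3$ such that the faces meeting the circle $\partial B(z,C_3r)$ avoid $B(z,2C_2r)$. To construct $\beta_2$, follow the ray from $y$ in direction $-\xi$, with the same kind of detours in the half plane $\{\zeta:(\zeta-z)\cdot\xi\le-cr\}$, until reaching one of these faces. Then move along their boundaries until meeting $\Gamma$. This is possible because these boundaries form a connected set that separates $w$ from $\partial\U$, provided $r_0$ is small.

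Claim~\ref{clm:arms} applies with $s=cr/2$ and bounded $R$. This proves (2).

\paragraph{Proof of (1).}
The upper bound is the maximum principle. On one of the arcs $I,I'$, the boundary value of $|U|$ is at least $1/\sqrt2$. By (P3), a walk started close to the midpoint of that arc is very likely to leave $\U$ close to that midpoint. So $|U|\ge1/2$ on $X\cap B'$, for some disc $B'$ of fixed radius, at a fixed positive distance from both $\partial\U$ and $z$.

Draw two segments from $z$ into $B'$, at an angle bounded below. If $\delta_0$ is small, we can keep them straight up to distance about $r_0/2$ from $z$, and follow them closely in $X$ from there on. Claim~\ref{clm:arms}, with a fixed small $s$, gives $1/2\le Cm(r_0)$.

\paragraph{Proof of (3).}
Suppose that the assertion fails along a sequence of scales $r_n\le\eps_n$ that are $(\eps_n,K)$-regular, where $\eps_n\to0$. Apply the affine maps in the definition of regularity. We may assume that the matrices converge. Divide the spinors by $m(r_n)$, which is positive by (1) and (2).

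By (2), the normalized spinors are bounded by $C(K)(1+|w|)^C$ on every fixed disc, for large $n$. By (P2), a subsequence converges locally uniformly on the double cover of $\C\setminus\{0\}$, to a spinor $u$. The limit is harmonic, because the walks converge to Brownian motion. It is not zero, because the maximum defining $m(r_n)$ is attained on the circle of radius $r_n$.

In the variable $\zeta=\sqrt w$, the function $u$ is odd, harmonic off $0$, bounded near $0$, and of polynomial growth. So it is a harmonic polynomial of odd degree $k$.

Suppose that $k\ge3$. Outside a large disc $\{|\zeta|\le R\}$, the zero set of $u$ consists of $2k$ disjoint curves tending to infinity. Let $t=4\max_{|\zeta|\le R}|u|$. Join three of these curves to $0$ by radii, and follow them far out. At their far ends, attach short disjoint circular arcs along which $u$ runs from $-2t$ to $2t$. For large $n$, these three sets contain three disjoint $t$-forks for the normalized spinor. This contradicts \eqref{eq:fork}.

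Hence $k=1$, and $u$ is homogeneous of degree $1/2$ in $w$. So $m(2r_n)/m(r_n)\to\sqrt2$, a contradiction. \qed

\subsection{Proof of Proposition~\ref{prop:loop}}

We show that the macroscopic part of the loop measure is bounded at every scale, and converges at regular scales. Convergence of loop soups on planar graphs was proved by Pang \cite{P}, under a bound on the density of vertices that we do not have.

Fix $\kappa>0$. Consider the loops in $B(z,r)$ of diameter at least $\kappa r$; those counted by $L(r)$ are among them if $\kappa\le1/2$. Each such loop visits two discs $A,A'$ from a finite family, of size depending only on $\kappa$ and $D$. We take these discs of radius $c\kappa r$, and at mutual distance at least $\kappa r/2$.

Let $S$ be the walk killed on leaving $B(z,2r)$. Let $T_0=0$, and let $T_{j+1}$ be the first visit to $A$ after the first visit to $A'$ that follows $T_j$. Root each loop uniformly at one of its returns to $A$ from $A'$. Then the integral of a function $F$ over the loops in $B(z,2r)$ that visit both discs equals
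\begin{equation}\label{eq:loops}
\sum_{j\ge1}\frac1j\sum_{v\in A}\mathbb E_v\bigl[F(S[0,T_j]);\ S(T_j)=v\bigr].
\end{equation}

Fix a vertex $v_0\in A$. The function $v\mapsto\PP_v[S(T_j)=v']$ is harmonic in $B(z,2r)\setminus A'$. So, by (P2),
\[
\sum_{v\in A}\PP_v[S(T_j)=v]\le C\,\PP_{v_0}[T_j<\infty].
\]
Watch the walk at its successive exits from discs of radius $\kappa r/8$. By (P4), with probability bounded below it leaves $B(z,2r)$ within a bounded number of such exits. Between two exits it makes a bounded number of passages between $A$ and $A'$. Therefore $\PP_{v_0}[T_j<\infty]\le C(1-c)^j$, with constants depending on $\kappa$. In particular $L(r)\le C$.

Now take a sequence of $(\eps_n,K)$-regular scales with $\eps_n\to0$, and rescale so that $z=0$ and $r=1$. We may assume that the matrices converge to some $a$. Let $F$ be bounded, uniformly continuous, and supported on loops in a compact subset of $B(0,2)$ that visit both discs. By the geometric bound, it suffices to treat each term of \eqref{eq:loops} separately.

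Partition $A$ into small cells, and choose a vertex $v_0$ in each cell. By (P2), the exit distributions from a somewhat larger disc, seen from $v_0$ and from another vertex of its cell, agree up to a factor close to $1$. Hence the contribution of the cell to the inner sum in \eqref{eq:loops} is
\[
\mathbb E_{v_0}\bigl[F(S[0,T_j]);\ S(T_j)\text{ lies in the cell}\bigr],
\]
where the path is closed by a segment. The errors, summed over the cells, tend to $0$ with the size of the cells, uniformly for large $n$. For generic cells, this expectation converges to the corresponding Brownian expectation.

So \eqref{eq:loops} has a limit that depends only on $a$, $F$, $A$ and $A'$. The same argument applies to the image of a fine square grid under $a^{1/2}$. For that graph the limit is given by the Brownian loop measure \cite{LT}. By a partition of unity, the loop measures restricted to macroscopic loops converge weakly to the Brownian loop measure with covariance $a$.

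Almost every Brownian loop avoids $0$, and has maximal modulus different from $1$ and $1/2$. Hence $L(r_n)$ converges to the Brownian mass of the odd loops that lie in $\U$ but not in $\frac12\U$. When $a$ is the identity, this mass is $\frac18\log2$ \cite[Section~4]{L14}. In general, a linear map replaces the two discs by homothetic ellipses. The measure on odd loops is invariant under dilations, so it is the product of $dr/r$ and a measure on shapes. Its mass between two homothetic ellipses thus depends only on their ratio, and is again $\frac18\log2$. \qed

\end{document}
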